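\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{MainThm}{Main Theorem}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Cnj}[Def]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\col}{\mathrm{col}}
\DeclareMathOperator{\ind}{ind}
\newcommand{\step}[2]{\par\smallskip\textsc{Step #1} (#2):\ }

\begin{document}

\begin{center}
{\Large\bfseries Existence of Diabolical Points in the Spectra of Triangles}\\[0.3cm]
Claude. Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.} We show that for every sufficiently large $j$ there are at least $cj^2$ pairwise non-similar scalene triangles whose $j$-th and $(j+1)$-st Dirichlet eigenvalues coincide. The number of degeneracies among the first $j$ levels of triangles is therefore at least of order $j^3$. This refutes the $j^{5/2}$ law predicted by Berry and Wilkinson in 1984. Each degeneracy is located by a loop of triangles over which an eigenline forms a M\"obius band. We set up these loops on a model made of two circular sectors. We then pass from the model to a triangle by a small surgery, whose first order effect determines the twist of the band.

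\textbf{Keywords.} Dirichlet spectrum, triangles, eigenvalue multiplicity, diabolical points, eigenbundles

\textbf{Mathematics Subject Classification 2020.} 35P05, 35P20, 58J50, 81Q70

\tableofcontents

\section{Introduction and statement of the results}

Let $T\subset\R^2$ be an open triangle. We consider the eigenvalue problem
\begin{align}\label{EqDirichlet}
-\Delta u=\lambda u,\qquad u\in H^1_0(T),
\end{align}
for real-valued functions, and we list its eigenvalues with multiplicity as $0<\lambda_1<\lambda_2\le\lambda_3\le\ldots$. Whether two of them agree depends only on the similarity class of $T$. A triangle is \emph{scalene} if its three angles are distinct, so that it has no symmetry. We prove the following about \eqref{EqDirichlet}.

\begin{MainThm}[existence of diabolical points]\label{Main}
There are $c>0$ and $j_0\in\N$ such that for every $j\ge j_0$ there exist at least $cj^2$ pairwise non-similar scalene triangles with
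\begin{align*}
\lambda_{j-1}<\lambda_j=\lambda_{j+1}<\lambda_{j+2}.
\end{align*}
Each of them is enclosed by a loop of scalene triangles along which $\lambda_j$ is simple and a continuously chosen normalized eigenfunction returns with the opposite sign.
\end{MainThm}

\subsection{The conjecture of Berry and Wilkinson}

According to von Neumann and Wigner \cite{vNW}, a double eigenvalue of a real symmetric operator imposes two conditions. Triangles modulo similarity depend on two parameters. One thus expects double eigenvalues at isolated shapes, with no symmetry to account for them. Berry and Wilkinson \cite{BW} named these shapes \emph{diabolical points} and found several numerically. The lowest one has $\lambda_5=\lambda_6$ and angles close to $130.57^\circ$, $30.73^\circ$ and $18.70^\circ$.

They also estimated how many there are. Let $n(i)\in\N\cup\{\infty\}$ be the number of similarity classes of scalene triangles with $\lambda_i=\lambda_{i+1}$, and let
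\begin{align*}
N_d(j):=\sum_{i<j}n(i)
\end{align*}
be the number of degeneracies among the first $j$ levels. From the level spacing distribution and the scaling of the cone angles they derived the following law, which their data supported.

\begin{Cnj}[\cite{BW}]\label{CnjBW}
The number $N_d(j)$ grows in proportion to $j^{5/2}$.
\end{Cnj}

\begin{Cor}\label{CorBW}
There is $c'>0$ such that $N_d(j)\ge c'j^3$ for all large $j$. In particular, Conjecture~\ref{CnjBW} is false.
\end{Cor}

\begin{proof}
Sum the bound $n(i)\ge ci^2$ of Main Theorem~\ref{Main} over $j_0\le i<j$.
\end{proof}

Counting the degeneracies of isosceles triangles as well would only increase $N_d(j)$, so the corollary does not depend on this convention.

\begin{Rem}[scope]
The triangles in Main Theorem~\ref{Main} are obtuse, with two angles of order $1/j$. We do not decide whether the exponent $5/2$ becomes correct when the shapes are confined to a compact set, and we prove no upper bound for $N_d(j)$. The degeneracies pass the sign test that Berry and Wilkinson used to identify diabolical points. We do not prove that they are isolated or that the eigenvalue surfaces meet in a nondegenerate cone. Neither property is needed for Corollary~\ref{CorBW}.
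\end{Rem}

\subsection{Proof strategy}

We follow the scheme by which Nowaczyk \cite{Now} found Dirac operators with a multiple eigenvalue. One builds a loop on an explicitly solvable model, moves it to the geometry of interest by surgery, and shows that an eigenbundle over the loop is not orientable. The conclusion then comes from his \emph{Lasso Lemma}, which we need in the following form.

\begin{Lem}[Lasso Lemma, cf.\ \cite{Now}]\label{LemLasso}
Let $D$ be a closed disc and $\partial D\subset Y\subset D$. If there is a real line bundle $E\to Y$ whose restriction to $\partial D$ is not trivial, then $Y\ne D$.
\end{Lem}

\begin{proof}
A line bundle over $D$ is trivial, and so is its restriction to $\partial D$.
\end{proof}

For us, $D$ is a small disc of triangles, $Y$ is the set where $\lambda_j$ is simple, and $E$ is the eigenline of $\lambda_j$. The set and the bundle are introduced in Sections~\ref{SectSet} and~\ref{SectBundle}. The work lies in the loops, which are constructed in Section~\ref{SectLoop}.

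The altitude cuts a thin obtuse triangle into two right triangles, each of which is nearly a circular sector. If we glue two exact sectors along their arcs, the variables separate and every eigenfunction has a transverse mode number $m$. We work at energies where only $m=1$ and $m=2$ occur. In the model, the $n_1$-th level of the first family crosses the $n_2$-th level of the second along a whole curve of shapes.

Replacing the arcs by the straight altitude couples the two levels. We compute the coupling in Lemma~\ref{LemCoupling}. It changes sign many times as the apex slides along the triangle, and a loop around a sign change carries a M\"obius band. For a given $j$, there are of order $j$ suitable pairs $(n_1,n_2)$, and each pair has of order $j$ suitable sign changes. This gives the bound $cj^2$.

\subsection{Comparison to earlier results}

The sign change of a real eigenfunction around a degeneracy goes back to Herzberg and Longuet-Higgins \cite{HLH,LH}. Arnold \cite{Arn} discussed the codimension of multiple eigenvalues for membranes, and Lax \cite{Lax} used a sign argument to force multiple eigenvalues in linear families of matrices.

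For triangles, Hillairet and Judge \cite{HJ} proved that almost every shape has simple spectrum. Endo and Liu \cite{EL} gave a computer-assisted proof that $\lambda_2$ is simple unless the triangle is equilateral. Multiple eigenvalues are classical for the equilateral triangle, its half, and the right isosceles triangle, whose spectra are explicit. In isosceles triangles they also arise when an even and an odd eigenfunction cross. We know of no earlier proof that a scalene triangle other than the half equilateral one has a multiple eigenvalue.

Thin triangles have been compared with sectors and other separable problems before, see \cite{Fre,FS,HJ,OB}. The expansions in \cite{Fre,FS,OB} concern a fixed index. Here the index is comparable to the length of the triangle, so that two families of levels are present at once. Our analytic tools are standard: the asymptotics of Bessel functions, a variation formula of Hadamard type, and a Schur complement.

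\section{Construction of the set}\label{SectSet}

We parametrize obtuse triangles by their two small angles and normalize the altitude to have length $\pi$.

\begin{Def}[construction of $X$ and $Y_j$]
Put $L(\nu):=\pi\cot(\pi/\nu)$ and
\begin{align*}
X:=\{(s,t)\in\R^2\mid 4<s<t\}.
\end{align*}
For $(s,t)\in X$, let $T(s,t)$ be the triangle with vertices $(-L(s),0)$, $(L(t),0)$ and $(0,\pi)$. We regard its eigenvalues $\lambda_j$ as functions on $X$ and define
\begin{align*}
Y_j:=\{(s,t)\in X\mid \lambda_j(s,t)\text{ is simple}\}.
\end{align*}
\end{Def}

The base angles of $T(s,t)$ are $\pi/s>\pi/t$, and the third angle is obtuse. Hence all these triangles are scalene, and distinct points of $X$ give non-similar triangles.

\begin{Rem}[a common function space]\label{RemCommon}
Let $T_0$ be the triangle with vertices $(\pm1,0)$ and $(0,\pi)$. Stretching its two halves horizontally by the factors $L(s)$ and $L(t)$ gives a bi-Lipschitz map $T_0\to T(s,t)$ that fixes the altitude pointwise. We use it to identify $H^1_0(T(s,t))$ with $H^1_0(T_0)$. The Dirichlet integral and the $L^2$-product become bounded symmetric forms on this fixed space, and they depend norm-continuously on $(s,t)$. By the min-max principle, every $\lambda_j$ is continuous on $X$. Thus $Y_j$ is open.
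\end{Rem}

\section{Construction of the bundle}\label{SectBundle}

\subsection{Definition and topology of $E_j$}

\begin{Def}[construction of $E_j$]
Let $E_j\subset Y_j\times H^1_0(T_0)$ be the set whose fibre over $(s,t)$ is the eigenspace of $\lambda_j(s,t)$.
\end{Def}

\begin{Lem}[continuity]
With the subspace topology, $E_j\to Y_j$ is a real line bundle.
\end{Lem}

\begin{proof}
Let $G(s,t)$ be the operator on $H^1_0(T_0)$ that represents the $L^2$-product with respect to the Dirichlet integral of $T(s,t)$. It is compact and self-adjoint for the latter product, and its eigenvalues are the numbers $1/\lambda_i$. By Remark~\ref{RemCommon} it is norm-continuous in $(s,t)$. Near a point of $Y_j$, the Riesz projection of $G$ for a small circle around $1/\lambda_j$ is therefore a continuous family of projections onto the fibres of $E_j$.
\end{proof}

\subsection{Detecting a M\"obius band}

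We read off the twist of $E_j$ from two Fourier coefficients on the altitude. Put $e_m(y):=\sqrt{2/\pi}\,\sin(my)$ and
\begin{align}\label{EqF}
F(u):=(f_1,f_2),\qquad f_m:=\int_0^\pi u(0,y)\,e_m(y)\,dy.
\end{align}
By the trace theorem, $F:H^1_0(T_0)\to\R^2$ is continuous. It does not depend on $(s,t)$.

\begin{Lem}[four sides]\label{LemFour}
Let $D\subset X$ be a closed parallelogram with closed sides $S_1,\ldots,S_4$ in cyclic order, and let $\partial D\subset Y_j$. Assume that every non-zero $u\in E_j$ satisfies
\begin{align*}
f_1\ne0\text{ over }S_1,\qquad f_1f_2<0\text{ over }S_2,\qquad f_2\ne0\text{ over }S_3,\qquad f_1f_2>0\text{ over }S_4.
\end{align*}
Then $E_j$ is not trivial over $\partial D$.
\end{Lem}

\begin{proof}
Suppose there is a continuous section without zeros. We may assume that $f_1>0$ on $S_1$. By continuity, $f_1>0>f_2$ on $S_2$, hence $f_2<0$ on $S_3$, hence $f_1,f_2<0$ on $S_4$. This is a contradiction at the corner $S_4\cap S_1$.
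\end{proof}

\section{Construction of the loop}\label{SectLoop}

\subsection{The sector}

We write the spectral parameter as $\lambda=\kappa^2$ with $2<\kappa<3$. For $m=1,2$ we define
\begin{align*}
k_m(\kappa)&:=\sqrt{\kappa^2-m^2}, &
\omega_m(\kappa)&:=\int_m^\kappa\frac{k_m(z)}{z}\,dz=k_m-m\arccos\frac m\kappa,\\
\varphi_m(\nu,\kappa)&:=\nu\,\omega_m(\kappa)+\frac\pi4, &
d_m(\nu,\kappa)&:=k_m\cot\varphi_m(\nu,\kappa).
\end{align*}
The quotient $k_2/k_1$ increases with $\kappa$. The integral formula therefore gives $\omega_2<(k_2/k_1)\,\omega_1$, that is,
\begin{align}\label{EqSpeeds}
\frac{\omega_2}{k_2}<\frac{\omega_1}{k_1}.
\end{align}
Since $\omega_m'=k_m/\kappa$, it follows that $R:=\omega_2/\omega_1$ is strictly increasing. Moreover, $R(\kappa)\to0$ as $\kappa\to2$. We fix a compact interval $K\subset(2,3)$ of positive length on which $R\le1/20$.

\begin{Def}[regular parameters]
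Let $0<\eta<1$. A pair $(\nu,\kappa)$ is \emph{$\eta$-regular} if $\kappa\in K$ and both $\varphi_1(\nu,\kappa)$ and $\varphi_2(\nu,\kappa)$ have distance at least $\eta$ from $\pi\Z$.
\end{Def}

In this subsection and the next, all constants depend only on $K$ and $\eta$.

Consider the sector of angle $\pi/\nu$ and radius $\nu$, whose arc has length $\pi$. In terms of polar coordinates $(r,\vartheta)$ we use
\begin{align*}
x:=r-\nu\in(-\nu,0),\qquad y:=\nu\vartheta\in(0,\pi),\qquad \rho:=1+x/\nu.
\end{align*}
The Euclidean metric is then $dx^2+\rho^2dy^2$. Let $H_\nu$ be the space of $H^1$-functions on the sector that vanish on the two radii, and put
\begin{align*}
q^0_\nu(u):=\int\big(u_x^2+\rho^{-2}u_y^2-\kappa^2u^2\big)\,\rho\,dx\,dy,\qquad u\in H_\nu.
\end{align*}
We use the same symbol for a quadratic form and its polarization. In the expansion $u=\sum_{m\ge1}u_m(x)e_m(y)$, the terms are $q^0_\nu$-orthogonal. We call $m=1,2$ the \emph{low modes} and $m\ge3$ the \emph{high modes}. For the low modes, the equation $-\Delta u=\kappa^2u$ has the regular solutions $U_m(x)e_m(y)$, where
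\begin{align*}
U_m(x):=\frac{J_{m\nu}(\kappa(\nu+x))}{J_{m\nu}(\kappa\nu)}.
\end{align*}

\begin{Lem}[low modes]\label{LemLow}
There is $w\in(0,1)$ such that the following holds for $m=1,2$ and all $\eta$-regular pairs $(\nu,\kappa)$ with $\nu$ large.
\begin{enumerate}
\item The function $U_m$ is well defined, and in $C^1([-w,0])$ we have
\begin{align*}
U_m=\hat U_m+O(\nu^{-1}),\qquad \hat U_m(x):=\frac{\sin(\varphi_m+k_mx)}{\sin\varphi_m}.
\end{align*}
In particular, $U_m'(0)=d_m+O(\nu^{-1})$.
\item The function $U_m$ has no zero in $[-w,0]$ and exactly $\lfloor\varphi_m/\pi\rfloor$ zeros in $(-\nu,-w)$.
\item If $v(x)e_m(y)\in H_\nu$, $v(0)=0$, and $v$ is a multiple of $U_m$ on $(-\nu,-w]$, then
\begin{align*}
q^0_\nu(ve_m)\ge\frac14\int_{-w}^0v'^2\,dx.
\end{align*}
\end{enumerate}
\end{Lem}

\begin{proof}
Apply Theorem~\ref{ThmBessel} with $\mu=m\nu$ and $z=\kappa\rho/m$. For $x\in[-1,0]$, the phase occurring there is
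\begin{align*}
\nu\,\omega_m(\kappa\rho)+\tfrac\pi4=\varphi_m+k_mx+O(\nu^{-1}).
\end{align*}
Up to a common positive factor independent of $x$, the function $J_{m\nu}(\kappa(\nu+x))$ and its $x$-derivative are therefore
\begin{align*}
\sin(\varphi_m+k_mx)+O(\nu^{-1})\qquad\text{and}\qquad k_m\cos(\varphi_m+k_mx)+O(\nu^{-1}).
\end{align*}
This proves (1).

If $w\le\eta/6$, then $\varphi_m+k_mx$ stays at distance at least $\eta/2$ from $\pi\Z$ for $x\in[-w,0]$. So $U_m$ has no zero there. Put $i:=\lfloor\varphi_m/\pi\rfloor$. By \eqref{EqDebyeJ}, the Bessel function has a zero below this interval with phase near $i\pi$, and a zero above it with phase near $(i+1)\pi$. By \eqref{EqZeros}, these are its $i$-th and $(i+1)$-st positive zeros. This proves (2).

We also obtain $|U_m'/U_m|\le C_\eta:=3\cot(\eta/2)+1$ on $[-w,0]$. For $v$ as in (3), integration by parts over $(-\nu,-w)$ gives
\begin{align*}
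q^0_\nu(ve_m)=\Big(\rho\,\frac{U_m'}{U_m}\,v^2\Big)(-w)+\int_{-w}^0\big(v'^2+(m^2\rho^{-2}-\kappa^2)v^2\big)\rho\,dx.
\end{align*}
On $[-w,0]$ we have $\frac12\le\rho\le1$ and $v^2\le w\int_{-w}^0v'^2$. The right hand side is thus at least $(\frac12-C_\eta w-9w^2)\int_{-w}^0v'^2$. It remains to fix $w\le\eta/6$ with $C_\eta w+9w^2\le\frac14$.
\end{proof}

We call $[-w,0]\times[0,\pi]$ the \emph{collar} and write $\|\cdot\|_{\col}$ for its flat $H^1$-norm.

\subsection{Surgery and eigenspaces}

We now cut the collar off the sector and glue in one with a straight end. The result is the right triangle $P_\nu$ with vertices $(0,0)$, $(L(\nu),0)$ and $(L(\nu),\pi)$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,-w]$ and $\chi(0)=1$. Put
\begin{align}\label{EqP}
h(y):=\frac{y^2}2-\frac{\pi^2}3,\qquad
p(u):=\int_{-w}^0\!\int_0^\pi\Big(\chi'h\,\big(u_y^2-u_x^2-\kappa^2u^2\big)-2\chi h'\,u_xu_y\Big)\,dy\,dx.
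\end{align}

\begin{Lem}[surgery]\label{LemSurgery}
For large $\nu$ there is a bi-Lipschitz map from the closed sector onto $\overline{P_\nu}$ with the following properties. It is the identity outside the collar, and it sends the point of the arc with coordinate $y$ to $(L(\nu),y)$. The pullback $q_\nu$ of the form $\int_{P_\nu}(|\nabla u|^2-\kappa^2u^2)$ satisfies
\begin{align}\label{EqSurgery}
q_\nu(u,v)=q^0_\nu(u,v)+\nu^{-1}p(u,v)+O(\nu^{-2})\,\|u\|_{\col}\|v\|_{\col},\qquad u,v\in H_\nu.
\end{align}
\end{Lem}

\begin{proof}
Write $L=L(\nu)=\nu-\pi^2/(3\nu)+O(\nu^{-3})$. In the coordinates of the sector, the Cartesian point $(L,y)$ is $(a(y),y+b(y))$, where
\begin{align*}
a(y)=\sqrt{L^2+y^2}-\nu=\nu^{-1}h(y)+O(\nu^{-3}),\qquad b(y)=\nu\arctan(y/L)-y=O(\nu^{-2}).
\end{align*}
These estimates hold in $C^1([0,\pi])$, and $b(0)=b(\pi)=0$. In the same coordinates, define
\begin{align*}
\Psi(x,y):=\big(x+\chi(x)a(y),\ y+\chi(x)b(y)\big).
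\end{align*}
This map is the identity for $x\le-w$ and is $C^1$-close to the identity on the collar. It preserves the lines $y=0$ and $y=\pi$, and it maps the arc onto the vertical leg of $P_\nu$. For large $\nu$ it is therefore a bi-Lipschitz map as required.

On the collar, $\Psi=\mathrm{id}+\nu^{-1}V+O(\nu^{-2})$ in $C^1$, with $V=\chi h\,\partial_x$. The metric there differs from $dx^2+dy^2$ by $O(\nu^{-1})$ in $C^1$. Up to the stated error, $q_\nu-q^0_\nu$ is thus $\nu^{-1}$ times the first variation of the flat form along $V$. This variation is
\begin{align*}
\int\Big((\operatorname{div}V)\big(|\nabla u|^2-\kappa^2u^2\big)-2\langle\nabla u,DV\,\nabla u\rangle\Big)\,dx\,dy=p(u). &\qedhere
\end{align*}
\end{proof}

\begin{Lem}[coupling]\label{LemCoupling}
For an $\eta$-regular pair $(\nu,\kappa)$ we have
\begin{align*}
p(\hat U_1e_1,\hat U_2e_2)=\tfrac89\,\beta(\nu,\kappa),\qquad\text{where}\qquad \beta:=d_1d_2+\kappa^2-\tfrac52.
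\end{align*}
\end{Lem}

\begin{proof}
Let $u$ be a linear combination of $\hat U_1e_1$ and $\hat U_2e_2$. Then $u_{xx}+u_{yy}+\kappa^2u=0$, and consequently
\begin{align*}
\partial_x\big(u_y^2-u_x^2-\kappa^2u^2\big)=2\,\partial_y(u_xu_y).
\end{align*}
Integrate the first term of \eqref{EqP} by parts in $x$ and then in $y$, using $u_x=0$ for $y=0,\pi$. The resulting interior term cancels the second term of \eqref{EqP}, and we are left with
\begin{align*}
p(u)=\int_0^\pi h\,\big(u_y^2-u_x^2-\kappa^2u^2\big)\big|_{x=0}\,dy.
\end{align*}
We polarize and insert $\hat U_m(0)=1$ and $\hat U_m'(0)=d_m$. This gives
\begin{align*}
p(\hat U_1e_1,\hat U_2e_2)=\frac2\pi\int_0^\pi h\,\Big(\cos y+\cos3y-\tfrac12(d_1d_2+\kappa^2)(\cos y-\cos3y)\Big)\,dy.
\end{align*}
Since $\int_0^\pi h\cos(ny)\,dy=(-1)^n\pi/n^2$ for $n\ge1$, the value is $-\frac{20}9+\frac89(d_1d_2+\kappa^2)$.
\end{proof}

The next theorem reduces the eigenvalue problem of the triangle to a matrix of size two. We write $\ind$ for the number of negative directions of a quadratic form.

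\begin{Thm}[reduction]\label{ThmReduction}
Let $(s,t)\in X$ with $s$ sufficiently large, and let $(s,\kappa)$ and $(t,\kappa)$ be $\eta$-regular. Put
\begin{align*}
N:=\sum_{m=1,2}\Big(\lfloor\varphi_m(s,\kappa)/\pi\rfloor+\lfloor\varphi_m(t,\kappa)/\pi\rfloor\Big).
\end{align*}
Then there is a real symmetric $2\times2$ matrix $M$ with the following properties.
\begin{enumerate}
\item The triangle $T(s,t)$ has exactly $N+\ind M$ eigenvalues that are smaller than $\kappa^2$.
\item The map $F$ from \eqref{EqF} sends $\ker(-\Delta-\kappa^2)$ isomorphically onto $\ker M$.
\item The entries of $M$ satisfy
\begin{align}
\label{EqDiag}M_{mm}&=d_m(s,\kappa)+d_m(t,\kappa)+O(s^{-1}),\qquad m=1,2,\\
\label{EqOff}M_{12}&=\frac89\Big(\frac{\beta(s,\kappa)}s+\frac{\beta(t,\kappa)}t\Big)+O(s^{-2}).
\end{align}
\end{enumerate}
\end{Thm}

\begin{proof}
The triangle $T(s,t)$ consists of a copy of $P_s$ and a mirror image of $P_t$, joined along the altitude. By Lemma~\ref{LemSurgery}, we may identify $H^1_0(T(s,t))$ with the space $\mathcal H$ of pairs in $H_s\oplus H_t$ that have the same trace at $x=0$. The form $\int(|\nabla u|^2-\kappa^2u^2)$ becomes $Q:=q_s+q_t$. Its index counts the eigenvalues below $\kappa^2$, and its null space is the eigenspace of $\kappa^2$. We put $Q^0:=q^0_s+q^0_t$ and let $\|\cdot\|_{\col}$ refer to both collars together.

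\step{1}{split the space}
For $m=1,2$, let $\psi_m\in\mathcal H$ be equal to $U_me_m$ on each half, with $\nu=s$ and $\nu=t$ respectively. We define three closed subspaces of $\mathcal H$.
\begin{itemize}
\item $\mathcal W$ is the span of $\psi_1$ and $\psi_2$.
\item $\mathcal I$ consists of the functions that have only low modes and vanish on both collars.
\item $\mathcal C$ consists of the functions whose low modes $u_m$ vanish at $x=0$ and are, on each half, multiples of $U_m$ for $x\le-w$. The high modes are unrestricted.
\end{itemize}
Because $U_m(0)=1$ and $U_m(-w)\ne0$, we have $\mathcal H=\mathcal W\oplus\mathcal I\oplus\mathcal C$. The $\mathcal W$-component of $u$ is $f_1\psi_1+f_2\psi_2$, where $(f_1,f_2)=F(u)$. The functions $U_me_m$ solve the eigenvalue equation on the sectors, so integration by parts shows that the three summands are $Q^0$-orthogonal. By \eqref{EqSurgery}, the difference $Q-Q^0$ involves only the collars. Hence $\mathcal I$ is also $Q$-orthogonal to $\mathcal W\oplus\mathcal C$, and $Q=Q^0$ on $\mathcal I$.

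\step{2}{the form on $\mathcal I$}
On $\mathcal I$ we have the low modes of the Dirichlet problems on the two sectors of radius $\nu-w$, where $\nu=s,t$. The square roots of their eigenvalues are the positive zeros of $J_{m\nu}$ divided by $\nu-w$. By Lemma~\ref{LemLow}(2), the form $Q|_{\mathcal I}$ has trivial null space and index $N$.

\step{3}{the form on $\mathcal C$}
For $m\ge3$ we have $m^2\rho^{-2}-\kappa^2\ge(1-\kappa^2/9)\,m^2\rho^{-2}$. Thus $Q^0$ dominates a fixed multiple of the Dirichlet integral on the high modes. Together with Lemma~\ref{LemLow}(3), this gives
\begin{align*}
Q^0(v)\ge c_1\big(\|v\|_{\col}^2+\|\nabla v_{\mathrm{high}}\|_{L^2}^2\big),\qquad v\in\mathcal C,
\end{align*}
with a uniform $c_1>0$. By \eqref{EqSurgery}, the same holds for $Q$ with $c_1/2$ once $s$ is large. Outside the collars, the low modes of $v$ are determined by their values at $x=-w$. So for fixed parameters the right hand side is equivalent to the squared $H^1$-norm on $\mathcal C$, and $Q|_{\mathcal C}$ is coercive.

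\step{4}{the matrix}
Define $M$ by
\begin{align*}
\langle Mf,f\rangle:=\min_{v\in\mathcal C}Q(\psi_f+v),\qquad\psi_f:=f_1\psi_1+f_2\psi_2.
\end{align*}
Assertions (1) and (2) follow from Lemma~\ref{LemSchur}. By Lemma~\ref{LemLow}(1), we have $\|\psi_f\|_{\col}=O(|f|)$. For $v\in\mathcal C$, Step~1 and \eqref{EqSurgery} therefore give
\begin{align*}
Q(\psi_f,v)=(Q-Q^0)(\psi_f,v)=O(s^{-1})\,|f|\,\|v\|_{\col}.
\end{align*}
In view of Step~3, minimizing over $v$ lowers $Q(\psi_f)$ by at most $O(s^{-2})|f|^2$. Hence
\begin{align*}
M_{mn}=Q(\psi_m,\psi_n)+O(s^{-2}).
\end{align*}
On each half, $q^0_\nu(U_me_m)=U_m'(0)=d_m+O(\nu^{-1})$, which yields \eqref{EqDiag}. Also $Q^0(\psi_1,\psi_2)=0$, so \eqref{EqOff} follows from \eqref{EqSurgery}, Lemma~\ref{LemLow}(1) and Lemma~\ref{LemCoupling}.
\end{proof}

\begin{Rem}[the lowest diabolical point]
If the error terms are dropped, the equation $M=0$ becomes
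\begin{align*}
(s+t)\,\omega_m=(n_m-\tfrac12)\pi\quad(m=1,2),\qquad\beta(s,\kappa)=0,
\end{align*}
with integers $n_1,n_2$. For $(n_1,n_2)=(5,1)$ this system has a solution with base angles near $32^\circ$ and $20^\circ$, close to the lowest example in \cite{BW}. These parameters are outside the range of our estimates, and the comparison plays no role in the proof.
\end{Rem}

\subsection{Loops of triangles}

We fix a compact interval $K'$ of positive length in the interior of $K$. We also fix $\eta\in(0,\pi/12)$ so small that
\begin{align}\label{EqEta}
k_1k_2\cot(2\eta)\cot(\pi/3)\ge8\qquad\text{on }K.
\end{align}

Let $n_1,n_2$ be positive integers with
\begin{align}\label{EqPair}
n_1+n_2=j+1,\qquad\frac{n_2-1/2}{n_1-1/2}\in R(K').
\end{align}
There are unique $\kappa_0\in K'$ and $\sigma_0>0$ such that
\begin{align}\label{EqCrossing}
\sigma_0\,\omega_m(\kappa_0)=(n_m-\tfrac12)\pi,\qquad m=1,2.
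\end{align}
Adding these two equations shows that $\sigma_0/j$ lies between two positive constants. We abbreviate $\theta_m(s):=\varphi_m(s,\kappa_0)$. For $\ell\in\N$, we define $s_0<s_1$ by
\begin{align*}
\theta_1(s_0)=\ell\pi+\tfrac\pi2,\qquad\theta_1(s_1)=(\ell+1)\pi-2\eta.
\end{align*}

\begin{Def}[admissible triples]
The triple $(n_1,n_2,\ell)$ is \emph{$j$-admissible} if \eqref{EqPair} holds and
\begin{align*}
[s_0,s_1]\subset[\sigma_0/4,\sigma_0/3],\qquad\theta_2([s_0,s_1])\subset[\pi/6,\pi/3]+\pi\Z.
\end{align*}
Given such a triple and $\varepsilon\in(0,1)$, we define the parallelogram
\begin{align*}
D:=\{(s,t)\mid s_0\le s\le s_1,\ |s+t-\sigma_0|\le\varepsilon\}.
\end{align*}
\end{Def}

For large $j$, the set $D$ lies in $X$, and both $s$ and $t$ are comparable to $j$ on it. Our loop is $\partial D$.

\begin{Lem}[number of loops]\label{LemCount}
There is $c>0$ such that for all large $j$ the number of $j$-admissible triples is at least $cj^2$.
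\end{Lem}

\begin{proof}
Given $n_1+n_2=j+1$, the second condition in \eqref{EqPair} says that $(n_2-\frac12)/j$ lies in a fixed subinterval of $(0,1)$ of positive length. So there are at least $c_2j$ such pairs, with $c_2>0$.

Fix one of them. Raising $\ell$ by one raises $\theta_2(s_0)$ by $\pi R(\kappa_0)\le\pi/20$, and $\theta_2(s_1)-\theta_2(s_0)\le\pi/40$. Let $i$ be an integer with
\begin{align*}
[i\pi,(i+1)\pi]\subset\theta_2([\sigma_0/4,\sigma_0/3]),
\end{align*}
and take the least $\ell$ with $\theta_2(s_0)\ge i\pi+\pi/6$. Then $\theta_2([s_0,s_1])\subset i\pi+[\pi/6,\pi/3]$. As $\theta_2$ is increasing, the triple is admissible. Different $i$ give different $\ell$, and there are at least $\sigma_0\omega_2(\kappa_0)/(12\pi)-2\ge c_3j$ such $i$, with $c_3>0$.
\end{proof}

\begin{Thm}[twisted eigenline]\label{ThmTwist}
There is $\varepsilon\in(0,1)$ such that the following holds for all large $j$ and all $j$-admissible triples $(n_1,n_2,\ell)$.
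\begin{enumerate}
\item On $D$ we have $\lambda_{j-1}<\lambda_j$ and $\lambda_{j+1}<\lambda_{j+2}$.
\item For $(s,t)\in D$ and $\kappa=\sqrt{\lambda_j(s,t)}$, we have $\kappa\in K$ and
\begin{align*}
|\varphi_m(s,\kappa)+\varphi_m(t,\kappa)-n_m\pi|<\tfrac\pi2\quad(m=1,2),\qquad\lfloor\varphi_1(s,\kappa)/\pi\rfloor=\ell.
\end{align*}
\item The loop $\partial D$ lies in $Y_j$, and $E_j$ is not trivial over it.
\end{enumerate}
\end{Thm}

\begin{proof}
Put $A:=\max_K(2\kappa\omega_1/k_1)$. For $(s,t)\in D$, we write $\xi:=s+t-\sigma_0$ and consider the window
\begin{align}\label{EqWindow}
\kappa=\kappa_0+\zeta/\sigma_0,\qquad|\zeta|\le A\varepsilon.
\end{align}
It lies in $K$ for large $j$. We choose $\varepsilon$ in Step~1, independently of $j$ and of the triple. All error terms are uniform in the triple, the triangle and $\zeta$.

\step{1}{control the phases}
By \eqref{EqCrossing} and Taylor's formula,
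\begin{align}\label{EqDetuning}
\delta_m:=\varphi_m(s,\kappa)+\varphi_m(t,\kappa)-n_m\pi=\frac{k_m(\kappa_0)}{\kappa_0}(\zeta-\zeta_m)+O(j^{-1}),
\end{align}
where
\begin{align*}
\zeta_m:=-\xi\,\frac{\kappa_0\,\omega_m(\kappa_0)}{k_m(\kappa_0)}.
\end{align*}
By \eqref{EqSpeeds}, we have $|\zeta_m|\le A\varepsilon/2$. Hence $|\delta_m|\le2A\varepsilon$ for large $j$. Since $0<\omega_m'<1$ and $s<\sigma_0$, we also have $|\varphi_m(s,\kappa)-\theta_m(s)|\le A\varepsilon$. It follows that both
\begin{align}\label{EqAngles}
\varphi_m(s,\kappa)\qquad\text{and}\qquad n_m\pi-\varphi_m(t,\kappa)=\varphi_m(s,\kappa)-\delta_m
\end{align}
are within $3A\varepsilon$ of $\theta_m(s)$.

By admissibility, $\theta_m(s)$ has distance at least $2\eta$ from $\pi\Z$. We require $3A\varepsilon\le\eta$. Then $(s,\kappa)$ and $(t,\kappa)$ are $\eta$-regular, and the two numbers in \eqref{EqAngles} lie in the same component of $\R\setminus\pi\Z$. Consequently,
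\begin{align*}
\lfloor\varphi_m(s,\kappa)/\pi\rfloor+\lfloor\varphi_m(t,\kappa)/\pi\rfloor=n_m-1,
\end{align*}
and Theorem~\ref{ThmReduction} applies throughout the window with $N=n_1+n_2-2=j-1$.

Now put
\begin{align*}
\beta_0(s):=k_1(\kappa_0)k_2(\kappa_0)\cot\theta_1(s)\cot\theta_2(s)+\kappa_0^2-\tfrac52.
\end{align*}
We have $\beta_0(s_0)=\kappa_0^2-\frac52>\frac32$. By \eqref{EqEta}, we have $\beta_0(s_1)<-8+\frac{13}2=-\frac32$. By \eqref{EqAngles}, $\cot\varphi_m(s,\kappa)$ is close to $\cot\theta_m(s)$ and $\cot\varphi_m(t,\kappa)$ is close to $-\cot\theta_m(s)$. The two minus signs cancel in the product $d_1d_2$. The cotangent is bounded and uniformly continuous at distance at least $\eta$ from $\pi\Z$. We can therefore fix $\varepsilon$ so small that for large $j$
\begin{align}\label{EqBeta}
|\beta(s,\kappa)-\beta_0(s)|\le1,\qquad|\beta(t,\kappa)-\beta_0(s)|\le1.
\end{align}

\step{2}{isolate two levels}
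By \eqref{EqAngles} and the mean value theorem,
\begin{align*}
d_m(s,\kappa)+d_m(t,\kappa)=-\frac{k_m\,\delta_m}{\sin^2\varphi^*}
\end{align*}
for some $\varphi^*$ at distance at least $\eta$ from $\pi\Z$. With \eqref{EqDiag}, \eqref{EqOff} and \eqref{EqDetuning}, we obtain
\begin{align}\label{EqMatrix}
M_{mm}=g_m\,(\zeta_m-\zeta)+O(j^{-1}),\qquad M_{12}=O(j^{-1}),
\end{align}
where the factors $g_m$ lie between two positive constants. Recall that $|\zeta_m|\le A\varepsilon/2$. For large $j$, the matrix $M$ is thus positive definite at $\zeta=-A\varepsilon$ and negative definite at $\zeta=A\varepsilon$.

By Theorem~\ref{ThmReduction}, neither endpoint of the window \eqref{EqWindow} is the square root of an eigenvalue. There are $j-1$ such roots below the left endpoint and $j+1$ below the right one. So the window contains $\sqrt{\lambda_j}$ and $\sqrt{\lambda_{j+1}}$ and no others. This proves (1), and (2) follows from Step~1.

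\step{3}{walk around the loop}
From now on let $\kappa=\sqrt{\lambda_j(s,t)}$. Exactly $j-1=N$ eigenvalues are smaller than $\kappa^2$. By Theorem~\ref{ThmReduction}, the matrix $M$ is positive semidefinite and singular, and $\lambda_j$ is simple whenever $M\ne0$. Let $u\ne0$ be an eigenfunction for $\lambda_j$. Then $(f_1,f_2)=F(u)$ is a non-zero element of $\ker M$. We examine the four sides of $D$ in cyclic order, for large $j$.

\emph{The side $S_1=\{\xi=\varepsilon\}$.} By \eqref{EqSpeeds}, the difference $\zeta_2-\zeta_1$ is bounded below by a positive constant. From $M_{11}\ge0$ and \eqref{EqMatrix}, we get $\zeta\le\zeta_1+O(j^{-1})$, and hence $M_{22}>0$. So $M\ne0$, and a kernel vector must have $f_1\ne0$.

\emph{The side $S_2=\{s=s_0\}$.} By \eqref{EqBeta}, both values of $\beta$ in \eqref{EqOff} are at least $\frac12$. As $s$ and $t$ are comparable to $j$, we get $M_{12}>0$. Semidefiniteness forces $M_{11}>0$. The equation $M_{11}f_1+M_{12}f_2=0$ then gives $f_1f_2<0$.

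\emph{The side $S_3=\{\xi=-\varepsilon\}$.} Here $\zeta_1-\zeta_2$ is bounded below by a positive constant. Exchanging the indices in the argument for $S_1$, we find $M_{11}>0$ and $f_2\ne0$.

\emph{The side $S_4=\{s=s_1\}$.} Both values of $\beta$ are at most $-\frac12$. Hence $M_{12}<0$ and $M_{11}>0$, which gives $f_1f_2>0$.

On every side $M\ne0$, so $\partial D\subset Y_j$. Assertion (3) now follows from Lemma~\ref{LemFour}.
\end{proof}

\section{Proof of Main Theorem \ref{Main}}

\begin{proof}
Let $j$ be so large that Lemma~\ref{LemCount} and Theorem~\ref{ThmTwist} apply.

\step{1}{catch a triangle with each loop}
Let $(n_1,n_2,\ell)$ be $j$-admissible, and let $D$ be its parallelogram. By Theorem~\ref{ThmTwist}(3), the bundle $E_j$ over $Y_j\cap D$ satisfies the hypothesis of Lemma~\ref{LemLasso}. So there is a point $(s,t)$ in the interior of $D$ at which $\lambda_j$ is not simple. By Theorem~\ref{ThmTwist}(1), the scalene triangle $T(s,t)$ satisfies
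\begin{align*}
\lambda_{j-1}<\lambda_j=\lambda_{j+1}<\lambda_{j+2}.
\end{align*}
The loop $\partial D$ encloses this point. Since $E_j$ is not trivial over $\partial D$, a normalized eigenfunction continued once around the loop returns with the opposite sign.

\step{2}{tell the triangles apart}
The similarity class of the triangle determines $(s,t)\in X$, and hence $\kappa=\sqrt{\lambda_j(s,t)}$. By Theorem~\ref{ThmTwist}(2), these three numbers determine $n_1$, $n_2$ and $\ell$. Different admissible triples therefore yield non-similar triangles. By Lemma~\ref{LemCount}, we have found at least $cj^2$ of them.
\end{proof}

\appendix

\section{Schur complements and Bessel functions}

We collect the two standard tools used in Section~\ref{SectLoop}.

\begin{Lem}[Schur complement]\label{LemSchur}
Let $Q$ be a bounded symmetric form on a real Hilbert space $\mathcal H=\mathcal W\oplus\mathcal I\oplus\mathcal C$, where the summands are closed and $\dim\mathcal W<\infty$. Assume that $\mathcal I$ is $Q$-orthogonal to $\mathcal W\oplus\mathcal C$, that $Q|_{\mathcal I}$ has trivial null space and finite index $N$, and that $Q|_{\mathcal C}$ is coercive. Then
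\begin{align*}
M(f):=\min_{v\in\mathcal C}Q(f+v)
\end{align*}
is a quadratic form on $\mathcal W$, and $\ind Q=N+\ind M$. The projection to $\mathcal W$ maps the null space of $Q$ isomorphically onto that of $M$.
\end{Lem}

\begin{proof}
By coercivity, there is a unique $v(f)\in\mathcal C$ such that $f+v(f)$ is $Q$-orthogonal to $\mathcal C$. It depends linearly on $f$ and realizes the minimum. Put $\mathcal W':=\{f+v(f)\mid f\in\mathcal W\}$. Then $\mathcal H=\mathcal W'\oplus\mathcal I\oplus\mathcal C$ is a $Q$-orthogonal decomposition, and the projection $\mathcal W'\to\mathcal W$ carries $Q$ to $M$. Indices and null spaces add over such a decomposition.
\end{proof}

\begin{Thm}[Debye, Olver; see {\cite[\S10.19(ii), \S10.21(viii), \S9.9(iv)]{NIST}}]\label{ThmBessel}
For $z>1$ and $\mu>0$, put
\begin{align*}
\Phi:=\mu\Big(\sqrt{z^2-1}-\arccos\frac1z\Big)+\frac\pi4,\qquad B:=\Big(\frac2{\pi\mu}\Big)^{1/2}(z^2-1)^{-1/4}.
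\end{align*}
As $\mu\to\infty$, uniformly for $z$ in a compact subset of $(1,\infty)$, we have
\begin{align}
\label{EqDebyeJ}J_\mu(\mu z)&=B\,\big(\sin\Phi+O(\mu^{-1})\big),\\
J_\mu'(\mu z)&=B\,\Big(\frac{\sqrt{z^2-1}}z\cos\Phi+O(\mu^{-1})\Big).
\end{align}
If $z$ lies in such a set and $\mu z$ is the $i$-th positive zero of $J_\mu$, then
\begin{align}\label{EqZeros}
\Phi=i\pi+O(\mu^{-1}).
\end{align}
\end{Thm}

\section*{List of symbols}

\begin{tabular}{ll}
$T(s,t)$ & triangle with base angles $\pi/s$, $\pi/t$ and altitude $\pi$\\
$X$, $Y_j$ & space of shapes, and its subset where $\lambda_j$ is simple\\
$E_j$ & eigenline bundle of $\lambda_j$ over $Y_j$\\
$F=(f_1,f_2)$ & first two Fourier coefficients on the altitude\\
$\kappa$ & square root of the spectral parameter\\
$k_m$, $\varphi_m$, $d_m$ & wave number, phase and logarithmic derivative of mode $m$ at the arc\\
$\beta$ & coupling of the two low modes\\
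$M$ & reduced matrix of Theorem~\ref{ThmReduction}\\
$D$ & parallelogram of an admissible triple
\end{tabular}

\end{document}
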